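# Adaptive unfitted finite element methods are instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loop *solve–estimate–mark–refine* for high-order unfitted discretizations of elliptic interface problems converges linearly and is instance optimal. At every step its total error is, up to a constant, as small as on the best mesh of comparable cardinality. This holds in every dimension, for every Lipschitz interface, every Dörfler parameter θ∈(0,1) and every positive LDG penalty. The constants are independent of the coefficient contrast and of how the interface cuts the mesh. The proof uses neither nested spaces nor quasi-orthogonality. It rests on a new locality estimate for the error estimator.

## 1. Previous results and what is new

Chen, Li and Xiang ([CLX], Numer. Math. 2021) proposed an adaptive unfitted local discontinuous Galerkin (LDG) method with cell merging. They proved a posteriori bounds and observed the optimal decay $N^{-p/2}$ numerically, but did not prove that the adaptive loop converges. The best related results I know, cited from memory, are these.

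* **Unfitted methods.** Later work supplies merging algorithms (Chen–Liu 2023, 2024) and further a posteriori bounds (Capatina–He 2021, Burman–He–Larson 2022). Rate optimality is known for nested-loop algorithms without doubled unknowns (Bonito–DeVore–Nochetto 2013, Berrone–Bonito–Stevenson–Verani 2019). I know of no convergence or optimality theorem for the standard loop with doubled unknowns.
* **Fitted methods.** Dörfler marking gives optimal algebraic rates for *sufficiently small* θ (Stevenson 2007, Cascón–Kreuzer–Nochetto–Siebert 2008, Carstensen–Feischl–Page–Praetorius 2014, Feischl 2022). Diening and Kreuzer (2020) showed that the usual axioms cannot remove this threshold, leaving the question open for PDEs.
* **Fitted DG methods.** Optimal rates are known for a *sufficiently large* penalty (Bonito–Nochetto 2010). Convergence without a rate is known for every coercive penalty (Kreuzer–Georgoulis 2018).
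* **Instance optimality without coarsening** is known for a modified maximum strategy on fitted two-dimensional meshes (Diening–Kreuzer–Stevenson 2016 and its extensions).

Theorem 3 proves linear convergence and instance optimality for unfitted methods, with neither threshold. To my knowledge, instance optimality of Dörfler marking and the range θ∈(0,1) are new even for the conforming Poisson problem, which is included.

**Scope.** Constants depend on the degree $p$. Integrals and linear solves are exact, and Dirichlet data are zero. The LDG method below is a variant of [CLX], with simpler merging and a modified estimator. The total error (2.2) contains data oscillation and jump terms on cut cells.

**Borrowed ideas.** I use doubled unknowns (Hansbo–Hansbo), merging (Johansson–Larson), ghost penalties (Burman), one-sided fluxes for high contrast (Burman–Guzmán–Sánchez–Sarkis), local best errors (Veeser), smooth atoms (Frazier–Jawerth), and strengthened Cauchy–Schwarz inequalities (Yserentant, Xu). Theorem 2 is in the spirit of the Nitsche–Schatz interior estimates, but localizes in position and scale simultaneously.

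## 2. Setting and theorems

### 2.1 Problem and meshes

Let $d\ge2$, let $\Omega\Subset(0,1)^d$ be a Lipschitz domain, and let $\Omega_1\Subset\Omega$ be a Lipschitz open set, possibly empty. Put
$$\Omega_2=\Omega\setminus\overline\Omega_1,\qquad \Gamma=\partial\Omega_1,\qquad \Sigma=\Gamma\cup\partial\Omega .$$
Let $a=a_i>0$ on the phase $\Omega_i$. Given $f\in L^2(\Omega)$, let $u\in H_0^1(\Omega)$ satisfy $(a\nabla u,\nabla z)=(f,z)$ for all $z\in H_0^1(\Omega)$. Unlabelled norms and inner products are those of $L^2(\Omega)$.

On Γ, the subscript $-$ denotes the phase with the smaller coefficient and $+$ the other. On $\partial\Omega$, $-$ denotes $\Omega_2$ and $+$ the exterior. All exterior traces are zero, and terms with a factor $a_+^{\pm1}$ are omitted on $\partial\Omega$. The normal $n$ points from $-$ to $+$, and $[v]=v_--v_+$.

Fix a dyadic $h_0$ so small that the following holds with $r_0=10\sqrt d\,h_0$.

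**(G)** In each ball $B(y,r_0)$ with $y\in\Sigma$, the set Σ is, in rotated coordinates, an $L$-Lipschitz graph $x_d=\gamma(x')$ separating the two sides. Distinct components of the same $\Omega_i$ are at least $r_0$ apart, as are Γ, $\partial\Omega$ and $\partial(0,1)^d$.

Every Lipschitz geometry satisfies (G) for small $h_0$. We call $(x',\sigma)$, with $\sigma=x_d-\gamma(x')$, *flat coordinates*.

Let $\mathcal D$ be the set of closed dyadic subcubes of the *root* $[0,1]^d$. Write $h_Q$ for the side of $Q$ and $\lambda Q$ for its open concentric dilate. A *mesh* $T$ is a finite dyadic partition of the root, with sides at most $h_0$, in which touching elements differ in size by at most a factor 2. Its mesh-size function is $h$, and $T_0$ is the uniform mesh of size $h_0$.

Join two cubes of $\mathcal D$ if they intersect and their sides differ by at most a factor 2. Let $\mathsf d$ be the graph distance, and put $A^r=\{Q\in\mathcal D:\mathsf d(Q,A)\le r\}$. The graph has bounded degree, so
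$$\#A^r\le C_d^{\,r}\,\#A. \tag{2.1}$$

For nonnegative families indexed by $T$, write
$$x(A)^2=\sum_{K\in A\cap T}x_K^2,\qquad \langle x_\bullet,y_\bullet\rangle=\sum_{\mathsf d(K,K')\le C}x_Ky_{K'} .$$
The notation $x_K\preceq y_K$ means $x_K\le C\,y(\{K\}^C)$.

Here and in $\lesssim,\simeq$, constants depend only on $d,p,h_0$, the shapes of the phases, and the constants in (H1)–(H3) below. They do not depend on $a_1,a_2,f,T$, or the position of Σ in the grid.

### 2.2 Discretizations

Put $Z_i=\Omega_i\cup\Gamma$, $T_i=\{K\in T:K\cap Z_i\ne\emptyset\}$ and $\Sigma_K=\Sigma\cap\overline{K\cap\Omega}$. A $(d-1)$-dimensional intersection $F=K\cap K'$ meeting $Z_i$ is an *$i$-face*, and we then write $K\sim_iK'$.

A *piecewise function* is a family $v=(v_{K,i})_{K\in T_i,\ i=1,2}$ with $v_{K,i}\in C^2(K)$. It represents the function equal to $v_{K,i}$ on $K\cap\Omega_i$. Its trace from $\Omega_i$ at almost every $x\in\partial\Omega_i$ comes from an element with $x\in\overline{K\cap\Omega_i}$. Jumps on $i$-faces use the functions $v_{K,i}$.

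Let $X_T$ consist of the families with $v_{K,i}\in\mathbb Q_p$, where $p\ge1$. For $v\in X_T$, define
$$g_{K,i}(v)^2=\sum_{K'\sim_iK}\frac{a_i}{h_K^2}\|v_{K,i}-v_{K',i}\|_K^2,\qquad j_K(v)^2=\sum_i g_{K,i}(v)^2+h_K^{-1}\|a_-^{1/2}[v]\|_{\Sigma_K}^2,$$
$$j(v)^2=\sum_Kj_K(v)^2,\qquad \|v\|_T^2=\|a^{1/2}\nabla_hv\|^2+j(v)^2 .$$
With $\{\cdot\}$ a fixed convex combination of the two traces on each face, set
$$b(v,w)=\sum_i\sum_{i\text{-faces }F}\int_{F\cap\Omega_i}a_i\{\partial_nv\}[w]+\int_\Sigma a_-\partial_nv_-[w],$$
$$J(v,w)=\sum_i\sum_{i\text{-faces }F}\frac{a_i}{h_F}\int_F[v][w]+\sum_K\frac1{h_K}\int_{\Sigma_K}a_-[v][w].$$

A *method* assigns to each mesh a subspace $W_T\subset X_T$ and a bilinear form $B$ on it, satisfying uniformly:

* **(H1)** There is a linear projection $\mathsf M:X_T\to W_T$ with $|v-\mathsf Mv|_K\preceq j_K(v)$, where
$$|v|_K=\sum_i a_i^{1/2}\sum_{k=0}^2h_K^{d/2-1+k}\|D^kv_{K,i}\|_{L^\infty(K)} .$$
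* **(H2)** $B(v,w)=(a\nabla_hv,\nabla_hw)-b(v,w)-b(w,v)+S(v,w)$, with $|S(v,w)|\lesssim\langle j_\bullet(v),j_\bullet(w)\rangle$.
* **(H3)** $B(v,v)\gtrsim\|v\|_T^2$.

The discrete solution $U_T\in W_T$ satisfies $B(U_T,w)=(f,w)$ for all $w\in W_T$. No relation between different meshes is assumed. Section 3 verifies the hypotheses for three methods.

**(M1) LDG with merging, for any $\alpha>0$.** Assign to each $K\in T_i$ an element $\pi_iK$, joined to $K$ by a bounded chain of $i$-faces, with $\pi_i^2=\pi_i$ and $|\pi_iK\cap\Omega_i|\ge\delta_0|\pi_iK|$. Such assignments always exist for small $\delta_0=\delta_0(d,L)$. Let $W_T=\{v:v_{K,i}=v_{\pi_iK,i}\}$. Define $\mathsf Lv\in W_T^d$ by requiring that, for $q\in W_T^d$, $(a\mathsf Lv,q)$ equals $b(w,v)$ with $\nabla w$ replaced by $q$. Set
$$B(v,w)=(a(\nabla_hv-\mathsf Lv),\nabla_hw-\mathsf Lw)+\alpha J(v,w).$$

**(M2) Interior penalty with ghost penalty.** Take $W_T=X_T$ and $S=\alpha J+\beta G$, where
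$$G(v,v)=\sum_i\sum_{K\in T_i,\ K\not\subset\overline\Omega_i}g_{K,i}(v)^2 .$$
Any $\alpha,\beta>0$ giving $B(v,v)\gtrsim\|a^{1/2}\nabla_hv\|^2+S(v,v)$ are allowed.

**(M3) Conforming elements.** Here $\Gamma=\emptyset$, $\overline\Omega$ is a union of cubes of $T_0$, $W_T=X_T\cap H_0^1(\Omega)$ and $S=0$.

### 2.3 Estimator and error

Let $\kappa=\frac18(1+L)^{-2}$. For $h_Q\le h_0$, define slightly enlarged cut cells and interface pieces:
$$Q_i=\{x\in\overline\Omega_i:\operatorname{dist}(x,Q\cap Z_i)<\kappa h_Q\},\qquad Q_\Sigma=(\Gamma\cap Q_1\cap Q_2)\cup(\partial\Omega\cap Q_2).$$
On Σ put $\tau(v)^2=a_-|\nabla_\Sigma[v]|^2+a_+^{-1}[a\partial_nv]^2$. The residual indicators are
$$\begin{aligned}\eta_K(v)^2={}&\sum_i\frac{h_K^2}{a_i}\|f+a_i\Delta v_{K,i}\|_{K_i}^2+\sum_i\sum_{i\text{-faces }F\subset K}a_i\big(h_K^{-1}\|[v]\|_F^2+h_K\|[\partial_nv]\|_F^2\big)\\&+h_K^{-1}\|a_-^{1/2}[v]\|_{\Sigma_K}^2+h_K\|\tau(v)\|_{\Sigma_K}^2 .\end{aligned}$$
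Write $\eta(v;A)$ for their $\ell^2$ norm on $A\cap T$, $\eta(v)=\eta(v;T)$, and $\eta_T=\eta(U_T)$. Let $\eta^0$ denote the indicators with $f=0$, so that $\eta_K(v+w)\le\eta_K(v)+\eta_K^0(w)$.

The *total error* is
$$\operatorname{Err}_T(v)^2=\|a^{1/2}\nabla_h(u-v)\|^2+J(v,v)+G(v,v)+\sum_Kh_K\|\tau(v)\|_{\Sigma_K}^2+\operatorname{osc}_T^2, \tag{2.2}$$
where $\operatorname{osc}_T^2=\sum_{K,i}a_i^{-1}h_K^2\min_{q\in\mathbb Q_p}\|f-q\|_{K_i}^2$. On the space (M3), only the energy error and the oscillation remain.

Finally, define the mesh-independent *local best error*
$$e_Q^2=\min_{P\in\mathbb Q_p^2}\Big\{\sum_i\Big(\frac{a_i}{h_Q^2}\|u-P_i\|_{Q_i}^2+a_i\|\nabla(u-P_i)\|_{Q_i}^2+\frac{h_Q^2}{a_i}\|f+a_i\Delta P_i\|_{Q_i}^2\Big)+h_Q\|\tau(P)\|_{Q_\Sigma}^2\Big\},$$
and put $E(T)^2=\sum_{K\in T}e_K^2$.

### 2.4 Algorithm and results

Fix θ∈(0,1) and $C_{\min}\ge1$. For $\ell=0,1,\dots$:

1. Compute $U_{T_\ell}$ and its indicators. Write $\eta_\ell=\eta_{T_\ell}$.
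2. Choose $M_\ell\subset T_\ell$ with $\eta(U_{T_\ell};M_\ell)^2\ge\theta\eta_\ell^2$, of cardinality at most $C_{\min}$ times the least possible.
3. Starting from $M_\ell$, recursively add every larger element touching one already selected. Split each selected element into $2^d$ children. The result is a mesh $T_{\ell+1}$.

**Theorem 1 (equivalence).** On every mesh,
$$\eta_T\simeq\operatorname{Err}_T(U_T)\simeq\min_{v\in X_T}\operatorname{Err}_T(v)\simeq E(T).$$

**Theorem 2 (locality).** For every $\varepsilon>0$ there are $R$ and $C_\varepsilon$ such that, for every mesh $T$ and every $M\subset T$,
$$\eta(U_T;M)^2\le C_\varepsilon\sum_{K\in T\cap M^R}e_K^2+\varepsilon\,\eta_T^2 .$$

**Theorem 3 (main theorem).** For every θ∈(0,1) there are $C,c>0$ and $q\in(0,1)$, depending additionally on θ and $C_{\min}$, such that
$$\eta_{\ell+k}\le Cq^k\eta_\ell\qquad(\ell,k\ge0).$$
Moreover, for every $\ell$ and every mesh $T'$ with $\#T'-\#T_0\le c\,(\#T_\ell-\#T_0)$,
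$$\operatorname{Err}_{T_\ell}(U_{T_\ell})\le C\min_{v\in X_{T'}}\operatorname{Err}_{T'}(v).$$

**Corollary 4 (rates).** Let $s>0$ and $\nu=2/(2s+1)$. Then $\eta_\ell=O((\#T_\ell)^{-s})$ if and only if $\#\{Q:e_Q>t\}=O(t^{-\nu})$ as $t\to0$.

In particular, suppose that for a finite set $\mathcal C$ and some $\beta\in(0,1]$, each $u|_{\Omega_i}$ extends to $u_i\in C^{p+1}(\mathbb R^d\setminus\mathcal C)$ with
$$|D^ku_i|\le C\operatorname{dist}(\cdot,\mathcal C)^{\beta+1-d/2-k},\qquad 1\le k\le p+1 .$$
Then $\eta_\ell=O((\#T_\ell)^{-p/d})$.

For $d=2$, this is the usual form of corner singularities and the rate observed in [CLX].

## 3. Preliminaries

We freely use scaled equivalence of norms on polynomials, the bound $|\Sigma\cap B(x,t)|\lesssim t^{d-1}$, and the following consequences of $a_-\le a_+$:
$$a_-^{1/2}|[v]|\le\sum_\pm a_\pm^{1/2}|v_\pm|,\qquad \tau(v)\lesssim\sum_\pm a_\pm^{1/2}|\nabla v_\pm| . \tag{3.1}$$

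**Lemma 1.**

(a) Every element meeting $2K$ touches $K$. There are at most $4^d$ of them, and the sets $2K$, $K\in T$, have bounded overlap.

(b) If $K\in T_i$, then $K_i\cap\Omega_i$ contains a ball of radius $\gtrsim h_K$ lying in a single element. So does $K_i\cap K_i'\cap\Omega_i$ if $K\sim_iK'$.

(c) If $K_i\cap K_i'\neq\emptyset$, then $K$ and $K'$ are joined by a chain of at most $4^d$ $i$-faces.

*Proof.* (a) Each dyadic cube of side $h_K/2$ touching $K$ lies in a single element, since otherwise a smaller element would touch $K$.

(b) Take $y\in K\cap Z_i$, respectively $y\in K\cap K'\cap Z_i$. By (G), $B(y,\kappa h_K/2)\cap\Omega_i$ contains a ball of comparable radius. A sub-ball of comparable radius avoids the grid of size $h_K/2$.

(c) Assume $h_K\ge h_{K'}$. There are $y\in K\cap Z_i$ and $y'\in K'\cap Z_i$ with $|y-y'|<2\kappa h_K$. Join them by a segment, taken in flat coordinates if the straight segment meets Σ. This path lies in $Z_i$ and has length at most $(1+L)^2\,2\kappa h_K=h_K/4$, so it lies in $2K$. Elements containing a common point of the path are joined by faces containing that point. Now use (a). ∎

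By (c), for $v\in X_T$ and $k=0,1$,
$$a_i^{1/2}h_K^{d/2-1+k}\,|D^k(v-v_{K,i})|\preceq g_{K,i}(v) \tag{3.2}$$
almost everywhere on $K_i$. The same holds for the traces from $\Omega_i$ on $K_i\cap\Sigma$.

**Lemma 2.** For $v\in X_T$,
$$j_K(v)\preceq\eta_K(v),\qquad j_K(v)\preceq\eta_K^0(v)\preceq|v|_K, \tag{3.3}$$
$$\sum_{K,i}a_i\|\nabla v_{K,i}\|_K^2+\eta^0(v)^2\lesssim\|v\|_T^2,\qquad \sum_K|v|_K^2\lesssim\|a^{1/2}h^{-1}v\|^2+j(v)^2 . \tag{3.4}$$

*Proof.* Let $F=K\cap K'$ be an $i$-face and $q=v_{K,i}-v_{K',i}$. A harmonic polynomial with zero Cauchy data on $F$ vanishes. Hence
$$h_K^{-2}\|q\|_K^2\lesssim h_K^{-1}\|q\|_F^2+h_K\|\partial_nq\|_F^2+h_K^2\|\Delta q\|_K^2 .$$
By Lemma 1(b),
$$a_i\|\Delta q\|_K\lesssim\|f+a_i\Delta v_{K,i}\|_{K_i}+\|f+a_i\Delta v_{K',i}\|_{K_i'} .$$
This proves $j_K\preceq\eta_K$ for every $f$, including $f=0$. The bound $\eta_K^0\preceq|v|_K$ follows from scaling and (3.1).

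For (3.4), bound the norms of $v_{K,i}$ and $\nabla v_{K,i}$ on $K$ by their norms on $K_i$, using Lemma 1(b), and apply (3.2). The value jumps in $\eta^0$ are bounded by $j$. Its other terms are bounded by the gradients on full cubes. ∎

**Lemma 3.** For every $v\in X_T$ there is $v^c\in H_0^1(\Omega)$ with
$$\|a^{1/2}\nabla_h(v-v^c)\|+\|a^{1/2}h^{-1}(v-v^c)\|\lesssim\min\{\eta(v),\eta^0(v)\}.$$

*Proof.* Normalize the functions $\big(1-2\operatorname{dist}(\cdot,K\cap Z_i)/(\kappa h_K)\big)_+$ to a Lipschitz partition of unity $\vartheta_{K,i}$ on $\overline\Omega_i$. Put $\tilde v=\sum_K\vartheta_{K,i}v_{K,i}$ on $\Omega_i$.

By Lemma 1(c), $\tilde v-v_{K,i}$ satisfies the bounds (3.2), with tangential derivatives on Σ. Thus $v-\tilde v$ satisfies the asserted estimate, and $\psi=[\tilde v]$ satisfies
$$\sum_K\Big(h_K^{-1}\|a_-^{1/2}\psi\|_{\Sigma_K}^2+h_K\|a_-^{1/2}\nabla_\Sigma\psi\|_{\Sigma_K}^2\Big)\lesssim\min\{\eta(v),\eta^0(v)\}^2 .$$
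Extend $\vartheta_{K,-}\psi$ to the $-$ side in flat coordinates by
$$\Psi_K(x',\sigma)=(\vartheta_{K,-}\psi)(x')\,\big(1-|\sigma|/(\kappa h_K)\big)_+ .$$
Its support lies in $2K$, and
$$h_K^{-2}\|\Psi_K\|^2+\|\nabla_h\Psi_K\|^2\lesssim h_K^{-1}\|\psi\|_{\Sigma\cap2K}^2+h_K\|\nabla_\Sigma\psi\|_{\Sigma\cap2K}^2 .$$
Take $v^c=\tilde v-\sum_K\Psi_K$. ∎

### Verification of the three methods

**(M1).** Set $\pi_iK=K$ if $|K\cap\Omega_i|\ge\delta_0|K|$. Otherwise take the element containing the ball of Lemma 1(b). For small $\delta_0$ this assignment is admissible, by Lemma 1(c).

For any admissible assignment, $(\mathsf Mv)_{K,i}=v_{\pi_iK,i}$ satisfies (H1). By the Remez inequality, a polynomial on $K$ is controlled by its norm on $\pi_iK\cap\Omega_i$. Testing the definition of $\mathsf Lv$ with its restriction to one merged cell therefore bounds $a^{1/2}\mathsf Lv$ there by the nearby terms of $J(v,v)^{1/2}$.

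Since $\nabla_hW_T\subset W_T^d$, (H2) holds with $S(v,w)=(a\mathsf Lv,\mathsf Lw)+\alpha J(v,w)$. The lifting bound also gives $\|a^{1/2}\nabla_hv\|^2+J(v,v)\lesssim B(v,v)$. Finally,
$$j(v)^2\lesssim J(v,v)+\sum_{K,i} a_i\|\nabla v_{K,i}\|_K^2\lesssim J(v,v)+\|a^{1/2}\nabla_hv\|^2,$$
which proves (H3).

**(M2).** Take $\mathsf M=I$. Then (H1) and (H2) are immediate. The polynomial difference across a face is controlled by $G$ if either element is cut, and otherwise by $J$ and the two gradients. This gives (H3).

**(M3).** Here $b=0$, and (H3) follows as for (M2). For (H1), define $\mathsf Mv$ from large elements to small ones. At a Lagrange node of $K\in T_2$, take:

* zero, if the node lies on $\partial\Omega$;
* otherwise the value already defined, if it lies in a larger element;
* otherwise the mean of $v$ over the elements of side $h_K$ containing it.

This is a projection onto $W_T$. A value taken from a larger element $K'$ depends only on the nodes in the smallest face of $K'$, of any dimension, containing the given node. That face lies in the parent of $K$, so it meets no element larger than $K'$. The recursion therefore has depth one. Nodal values of $v-\mathsf Mv$ are bounded by nearby polynomial differences and boundary values, which gives (H1).

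## 4. A contrast-independent multilevel decomposition

A *smooth pair* is $\phi=(\phi_1,\phi_2)\in C^\infty(\mathbb R^d)^2$ with $[\phi]=0$ on Σ. It is a piecewise function on every mesh and represents an element of $H_0^1(\Omega)$.

An *atom at $Q$ of size $c_Q$* is a smooth pair $\phi_Q$, supported in $2Q$, such that
$$a_i^{1/2}|D^k\phi_{Q,i}|\le c_Qh_Q^{1-k-d/2}\qquad(k=0,1,2)$$
on every cube of $(T_0)_i$. For the root cube we omit $k=0$. Write $\phi_A=\sum_{Q\in A}\phi_Q$ and $\|c\|_A^2=\sum_{Q\in A}c_Q^2$.

Let $\widehat T$ consist of the elements of $T$ and their ancestors. For a smooth pair, define
$$\omega_K(\phi)=\sum_{i:K\in T_i}a_i^{1/2}h_K^{d/2}\Big(h_K\|D^2\phi_i\|_{L^\infty(K)}+\mathbf 1_{K\cap\Sigma\ne\emptyset}\|\nabla\phi_i\|_{L^\infty(K)}\Big).$$

**Lemma 4.** For any family of atoms,
$$|(a\nabla\phi_A,\nabla\phi_{A'})|\lesssim2^{-\mathsf d(A,A')/2}\|c\|_A\|c\|_{A'}, \tag{4.1}$$
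$$\omega(\phi_A;M)\lesssim2^{-\mathsf d(A,M)/2}\|c\|_A\qquad(A\subset\widehat T,\ M\subset T), \tag{4.2}$$
$$\|a^{1/2}h^{-1}\phi_{\mathcal D\setminus\widehat T}\|\lesssim\|c\|_{\mathcal D}. \tag{4.3}$$

*Proof.* If $h_{Q'}=2^{-m}h_Q$ with $m\ge-1$ and $2Q\cap2Q'\ne\emptyset$, put
$$\mathsf k(Q,Q')=2^{-md/2}\big(2^{-m}+\mathbf 1_{2Q'\cap\Sigma\neq\emptyset}\big).$$
Otherwise put $\mathsf k(Q,Q')=0$.

Fix $m$. Each $Q'$ has $O(1)$ partners $Q$. Each $Q$ has $O(2^{md})$ partners $Q'$, and for only $O(2^{m(d-1)})$ of them does $2Q'$ meet Σ. So $\sum_{Q'}\mathsf k(Q,Q')^2\lesssim2^{-m}$, and this part of the matrix has $\ell^2$ operator norm $\lesssim2^{-m/2}$. Partners satisfy $\mathsf d(Q,Q')\le m+3$. Summing over $m$, the restriction of $\mathsf k$ to $A\times A'$ has norm $\lesssim2^{-\mathsf d(A,A')/2}$.

For $h_{Q'}\le h_Q$ we have $|(a\nabla\phi_Q,\nabla\phi_{Q'})|\lesssim\mathsf k(Q,Q')c_Qc_{Q'}$. If $2Q'$ meets Σ, this follows from the gradient bounds. Otherwise integrate by parts, putting both derivatives on $\phi_Q$. This proves (4.1).

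Let $Q\in\widehat T$. An element $K$ larger than $Q$ that meets $2Q$ touches an element inside $Q$, so $h_K\le2h_Q$. Hence $\omega_K(\phi_Q)\lesssim\mathsf k(Q,K)c_Q$ for all $K\in T$, which proves (4.2).

If $Q\notin\widehat T$, then $Q$ lies $m\ge1$ generations below an element, and $\|a^{1/2}h^{-1}\phi_Q\|\lesssim2^{-m}c_Q$. For fixed $m$, the supports have bounded overlap by Lemma 1(a). Summing over $m$ gives (4.3). ∎

**Lemma 5.** Every $z\in H_0^1(\Omega)$ is an $H^1$-convergent sum of atoms with $\|c\|_{\mathcal D}\lesssim\|a^{1/2}\nabla z\|$. Moreover,
$$\sum_{K,i}a_ih_K^{-2}\min_{t\in\mathbb R}\|z-t\|_{K_i}^2\lesssim\|a^{1/2}\nabla z\|^2 . \tag{4.4}$$

*Proof. Separating the coefficients.* Let $\Omega_{\rm hi}$ be the phase with the larger coefficient and $\Omega_{\rm lo}$ the other. If $\Gamma=\emptyset$, take $\Omega_{\rm hi}=\Omega$.

For each component $O\Subset\Omega$ of $\Omega_{\rm hi}$, let $z_O$ be the mean of $z$ on $O$. Let $\zeta_O$ be a smooth cutoff equal to one within distance $2\sqrt d\,h_0$ of $O$ and zero beyond twice that distance. Put $z^0=\sum_Oz_O\zeta_O$.

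The Poincaré and Friedrichs inequalities give $\|z-z^0\|_{H^1(\Omega_{\rm hi})}\lesssim\|\nabla z\|_{\Omega_{\rm hi}}$. Extend $(z-z^0)|_{\Omega_{\rm hi}}$ boundedly to $z^{\rm hi}\in H_0^1(\Omega)$. Then $z^{\rm lo}=z-z^0-z^{\rm hi}$ lies in $H_0^1(\Omega_{\rm lo})$, and
$$a_{\rm hi}\|\nabla z^{\rm hi}\|^2+a_{\rm lo}\Big(\|\nabla z^{\rm lo}\|^2+\sum_Oz_O^2\Big)\lesssim\|a^{1/2}\nabla z\|^2 . \tag{4.5}$$
Poincaré's inequality on $2K$ now gives (4.4). For the low phase apply it to $z$, extended by zero. For the high phase apply it to $z^{\rm hi}$, which differs from $z$ by a constant on $K_{\rm hi}$.

*Scalar decomposition.* Let $O\in\{\Omega,\Omega_{\rm lo}\}$ and $v\in H_0^1(O)$, extended by zero. Let $\varphi_m$ be the rescaling of a fixed even mollifier to radius $2^{-m}$, and let $\chi_m$ be the indicator of $\{\operatorname{dist}(\cdot,\partial O)\le2^{1-m}\}$. Then
$$v_m=\varphi_m*((1-\chi_m)v)\in C_c^\infty(O),\qquad v_0=0,\qquad v_m\to v\ \text{ in }L^2 .$$
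For each fixed $k\ge0$,
$$\sum_{m\ge1}4^{m(1-k)}\|D^k(v_m-v_{m-1})\|^2\lesssim\|\nabla v\|^2 .$$
For the terms $(\varphi_m-\varphi_{m-1})*v$ this follows from Plancherel's theorem, since $\hat\varphi(\xi)-\hat\varphi(2\xi)$ is $O(|\xi|^2)$ and rapidly decreasing. For the remaining terms it follows from Young's inequality and Hardy's inequality on Lipschitz sets:
$$\sum_m4^m\|\chi_mv\|^2\lesssim\int_O \frac{v^2}{\operatorname{dist}(\cdot,\partial O)^2}\lesssim\|\nabla v\|^2 .$$

Split $v_m-v_{m-1}$ into pieces $v_Q\in C_c^\infty(O\cap2Q)$, $h_Q=2^{-m}$, by a scaled smooth partition of unity. Sobolev embedding gives
$$\sum_Q\max_{k\le2}\big(h_Q^{k-1+d/2}\|D^kv_Q\|_\infty\big)^2\lesssim\|\nabla v\|^2 .$$

*Atoms.* Apply this to $z^{\rm hi}$ and $z^{\rm lo}$, and set $\phi_{Q,\rm hi}=z_Q^{\rm hi}$ and $\phi_{Q,\rm lo}=z_Q^{\rm hi}+z_Q^{\rm lo}$. At the root take $(z^0,z^0)$, whose derivatives vanish on the cubes of $(T_0)_{\rm hi}$. The bound on $c$ follows from (4.5), and convergence in $H^1$ from (4.1). ∎

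## 5. Local best errors

Put $\delta_K(z)^2=h_K^{-2}\|a^{1/2}z\|_{K\cap\Omega}^2+a_+h_K^{-1}\|z_+\|_{\Gamma\cap K}^2$. Clearly $\delta_K(v)\preceq|v|_K$ for piecewise functions.

**Lemma 6.**

(a) For every $v\in X_T$, $\ \eta(v)+E(T)\lesssim\operatorname{Err}_T(v)$.

(b) There is $V\in W_T$ with $\eta_K(V)+\delta_K(u-V)\preceq e_K$.

*Proof.* (a) Fix $i$. Let $q_K$ be the minimizing polynomial in the oscillation and put $r_K=q_K+a_i\Delta v_{K,i}$. Call $K$ *thick* if $K\cap\Omega_i$ contains a ball of radius $ch_K$, for a small fixed $c$. Testing the equation with $r_K$ times a bump function in that ball gives
$$h_K\|r_K\|_K\lesssim a_i\|\nabla(u-v)\|_{K\cap\Omega_i}+h_K\|f-q_K\|_{K_i}.$$

By Lemma 1, every $K\in T_i$ is joined to a thick element by a bounded chain. Stop at the first thick element, so that all earlier ones are cut. For consecutive elements, $q_K-q_{K'}$ is controlled by the oscillation, by Lemma 1(b), and $\Delta(v_{K,i}-v_{K',i})$ is controlled by $G$. This bounds all element residuals.

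Flux jumps on faces of cut elements are controlled by $G$. On a face between uncut elements, the standard face-bubble test bounds them by the energy error and the two element residuals. The other terms of η occur in Err. Thus $\eta(v)\lesssim\operatorname{Err}_T(v)$.

To bound $e_K$, choose $P_i=v_{K,i}+\text{constant}$ and write
$$u-v_{K,i}=(u-v^c)+(v^c-v)+(v-v_{K,i}).$$
Apply (4.4), Lemma 3 and (3.2) to the three terms. The element residual is unchanged, and (3.1)–(3.2) compare $\tau(P)$ with $\tau(v)$. Hence $E(T)\lesssim\|a^{1/2}\nabla_h(u-v)\|+\eta(v)$.

(b) Let $P\in X_T$ collect the minimizers defining $e_K$. Comparing adjacent polynomials with $u$ on the ball of Lemma 1(b) gives $g_{K,i}(P)\preceq e_K$.

Vertical segments of length $\kappa h_K$ from $\Sigma_K$ into an adjacent phase $\Omega_i$ lie in $K_i$. The one-dimensional trace inequality therefore gives $a_ih_K^{-1}\|u-P_{K,i}\|_{\Sigma_K}^2\lesssim e_K^2$. With $[u]=0$ and (3.2), we obtain $\eta_K(P)+\delta_K(u-P)\preceq e_K$. Take $V=\mathsf MP$ and use (H1) and (3.3). ∎

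The next lemma shows that local best errors are summable over *all* finer scales.

**Lemma 7.** For every mesh,
$$\sum_{K\in T}\ \sum_{Q\in\mathcal D,\ Q\subset K}e_Q^2\lesssim E(T)^2 .$$

*Proof.* Fix a small $\epsilon_0=\epsilon_0(d,L)$. If $Q\subset K$, then $Q_i\subset K_i$ and $Q_\Sigma\subset K_\Sigma$. So the boundedly many descendants with $h_Q\ge\epsilon_0h_K$ satisfy $e_Q\lesssim e_K$. Now assume $h_Q<\epsilon_0h_K$.

*Cubes with $4Q\cap\Sigma=\emptyset$.* Either $e_Q=0$, or $4Q\subset O:=K_i\cap\Omega_i$ for some $i$. Let $P$ be the minimizer for $K$ and $z=u-P_i$. Adding an affine function to $P_i$ gives $e_Q^2\lesssim a_ih_Q^2\|D^2z\|_{2Q}^2$.

On $2Q$ we have $\rho:=\operatorname{dist}(\cdot,\partial O)\ge h_Q$. The sum over these $Q$ is therefore at most a constant times
$$a_i\|\rho D^2z\|_O^2\lesssim a_i\big(\|\nabla z\|_O^2+\|\rho\Delta z\|_O^2\big)\lesssim e_K^2 .$$
The first inequality is interior $H^2$ regularity summed over a Whitney covering of $O$.

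*Cubes with a point $y\in4Q\cap\Sigma$.* Assign $Q$ to an element $K'$ with $y\in\Sigma_{K'}$. It touches $K$. Let $P$ be the minimizer for $K'$, fix flat coordinates near $K'$, and put
$$\Xi_t=\{|x'-y'|<t,\ |\sigma|<t\}.$$
Choose $t=Ch_Q$ so that $2Q\subset\Xi_t$. For small $\epsilon_0$, the cylinder $\Xi=\Xi_{2t}$ lies in $B(y,\kappa h_{K'})$. Write $\Sigma'=\Sigma\cap\Xi$. Volume integrals below are restricted to Ω.

On each side let $z_\pm=u-P_\pm-c_\pm$, where the constant $c_\pm$ makes the mean over $t<|\sigma|<2t$ vanish. On an exterior side put $z_+=0$. Cauchy–Schwarz bounds the squared oscillation of $z_\pm$ on each vertical segment by $Ct\int(|\sigma|/t)^{1/2}|\partial_\sigma z_\pm|^2\,d\sigma$. Combining this with Poincaré's inequality on $t<|\sigma|<2t$ gives
$$t^{-2}\|a^{1/2}z\|_\Xi^2+t^{-1}\sum_\pm a_\pm\|z_\pm\|_{\Sigma'}^2\lesssim H_Q:=\int_\Xi a\,(|\sigma|/t)^{1/2}\,|\nabla(u-P)|^2 . \tag{5.1}$$

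Let $\Psi(x',\sigma)=[z](x')$ on the $-$ side and $\Psi=0$ on the $+$ side. Since $\nabla_\Sigma[z]=-\nabla_\Sigma[P]$,
$$t^{-2}\|a^{1/2}\Psi\|_\Xi^2+\|a^{1/2}\nabla_h\Psi\|_\Xi^2\lesssim H_Q+t\|\tau(P)\|_{\Sigma'}^2 .$$

Let ξ be a Lipschitz cutoff in Ξ, equal to one on $\Xi_t$, with $|\nabla\xi|\lesssim t^{-1}$. Then $\psi=\xi^2(z-\Psi)\in H_0^1(\Omega)$, and
$$(a\nabla_hz,\nabla\psi)=(f+a\Delta P,\psi)-\int_\Gamma[a\partial_nP]\,\xi^2z_+ .$$
Young's inequality bounds $\|a^{1/2}\xi\nabla_hz\|^2$. Using $P+c$ in the definition of $e_Q$, together with (5.1), gives
$$e_Q^2\lesssim H_Q+t^2\|a^{-1/2}(f+a\Delta P)\|_\Xi^2+t\|\tau(P)\|_{\Sigma'}^2 .$$

Sum over the cubes assigned to $K'$. At each level the cylinders have bounded overlap. The values of $t$ form a geometric sequence, so
$$\sum_{t>|\sigma|/2}(|\sigma|/t)^{1/2}\lesssim1,\qquad \sum t^2\lesssim h_{K'}^2,\qquad \sum t\lesssim h_{K'} .$$
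The total is $\lesssim e_{K'}^2$. ∎

## 6. Proof of Theorems 1 and 2

Fix $T$, and write $U=U_T$ and $E=E(T)$.

### 6.1 Residual identities

Apply the Gauss–Green formula for BV fields on each Lipschitz set $\Omega_i$. For piecewise functions it gives
$$(a\nabla_hv,\nabla_hw)-b(v,w)=-(a\Delta_hv,w)+\sum_{i,F}\int_{F\cap\Omega_i}a_i[\partial_nv]\{w\}^*+\int_\Gamma[a\partial_nv]w_+, \tag{6.1}$$
where $\{\cdot\}^*$ uses the complementary weights.

Put $\operatorname{Res}(v;w)=(f,w)-(a\nabla_hv,\nabla_hw)+b(v,w)$. For $v\in X_T$ and any piecewise function $w$, (6.1) and Cauchy–Schwarz give
$$|\operatorname{Res}(v;w)|+|b(w,v)|\lesssim\langle\eta_\bullet(v),|w|_\bullet\rangle . \tag{6.2}$$
For $v,w\in W_T$,
$$(f,w)-B(v,w)=\operatorname{Res}(v;w)+b(w,v)-S(v,w). \tag{6.3}$$

For a smooth pair φ, let $\Pi_0\phi\in X_T$ consist of the affine Taylor polynomials at the element centres, and set $\Pi=\mathsf M\Pi_0$. Taylor's theorem gives $|\phi-\Pi_0\phi|_K\lesssim\omega_K(\phi)$.

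The element residuals in $\eta^0(\Pi_0\phi)$ vanish. Its face jumps and its value jump on Σ are those of $\Pi_0\phi-\phi$. Its τ term is controlled by (3.1). Hence (H1) and (3.3) yield
$$|\phi-\Pi\phi|_K+\eta_K^0(\Pi\phi)\preceq\omega_K(\phi). \tag{6.4}$$

### 6.2 Reliability

Expand $z\in H_0^1(\Omega)$ by Lemma 5 and put $\phi=\phi_{\widehat T}$. By (4.1), (4.2) and (6.4), $\|\Pi\phi\|_T\lesssim\|c\|_{\mathcal D}$. The discrete equation, (6.3) and (3.4) give
$$|\operatorname{Res}(U;\Pi\phi)|\le|b(\Pi\phi,U)|+|S(U,\Pi\phi)|\lesssim j(U)\|\Pi\phi\|_T\lesssim\eta_T\|c\|_{\mathcal D}.$$
By (6.2), the same bound holds for $\operatorname{Res}(U;\phi-\Pi\phi)$.

Now let $Q$ lie $m\ge1$ generations below an element. Insert the bound $a_i^{1/2}|\phi_{Q,i}|\le c_Qh_Q^{1-d/2}$ into (6.1). The weighted $L^2$ norms of the volume and jump residuals on $2Q$ then appear with factors $c_Qh_Q$ and $c_Qh_Q^{1/2}$, respectively. By bounded overlap, these cubes together contribute $\lesssim2^{-m/2}\eta_T\|c\|_{\mathcal D}$. Summing over $m$,
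$$(a\nabla_h(u-U),\nabla z)=\operatorname{Res}(U;z)\lesssim\eta_T\|a^{1/2}\nabla z\| .$$

Take $z=u-U^c$ and use Lemma 3 to bound the energy error. The other terms of Err are bounded by the definition of η and (3.3). Thus
$$\operatorname{Err}_T(U)\lesssim\eta_T . \tag{6.5}$$

### 6.3 Two local pairings

For $w\in W_T$ and a smooth pair φ, define the *defect*
$$\varrho_K=|w-\phi|_K+\eta_K^0(w)+\omega_K(\phi).$$

**Lemma 8.** Let $V$ be as in Lemma 6(b). If $(w,\phi)$ and $(w',\phi')$ have defects ϱ and ϱ′, then
$$|B(U-V,w)|\lesssim\langle e_\bullet,\varrho_\bullet\rangle,\qquad |B(w',w)-(a\nabla\phi',\nabla\phi)|\lesssim\langle\varrho'_\bullet,\varrho_\bullet\rangle .$$

*Proof.* Put $\mathcal A(z)=(a\nabla\phi,\nabla_hz)-b(\phi,z)$. By (6.1),
$$\mathcal A(z)=-(a\Delta\phi,z)+\int_\Gamma[a\partial_n\phi]z_+,\qquad\text{so}\qquad|\mathcal A(z)|\lesssim\sum_K\omega_K(\phi)\,\delta_K(z).$$
This remains true when an $H_0^1$ function is added to $z$.

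In (6.3), replace $w$ by φ in the first two terms, using (6.2). Bound $S$ by (H2) and (3.3). Since $b(v,\phi)=0$, we get
$$(f,w)-B(v,w)=(f,\phi)-\mathcal A(v)+O\big(\langle\eta_\bullet(v),\varrho_\bullet\rangle\big).$$
For the first claim, take $v=V$ and use $(f,\phi)=\mathcal A(u)$ and Lemma 6(b). For the second, use the same identity with $f=0$ and $v=w'$, and write $\mathcal A(w')=(a\nabla\phi',\nabla\phi)+\mathcal A(w'-\phi')$. ∎

### 6.4 Cutting the discrete error in position and scale

Let $w=U-V$. Expand $w^c$ by Lemma 5, and put $\phi=\phi_{\widehat T}$ and $y=w-\Pi\phi\in W_T$. Lemmas 2, 3 and 5 give $\|c\|_{\mathcal D}\lesssim\|w\|_T$. Write
$$y=(w-w^c)+(w^c-\phi)+(\phi-\Pi\phi).$$
Lemma 3, (4.3), (6.4) and (4.2) give $\|a^{1/2}h^{-1}y\|\lesssim\|w\|_T$. Also $j(y)\le j(w)+j(\Pi\phi)\lesssim\|w\|_T$. By (3.4), $\sum_K|y|_K^2\lesssim\|w\|_T^2$.

For $A\subset\mathcal D$, let $\mathbf 1_Ay$ retain only the polynomials of $y$ belonging to elements of $A$. Define
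$$w_A=\Pi\phi_{A\cap\widehat T}+\mathsf M(\mathbf 1_Ay)\in W_T,\qquad \mu(A)^2=\sum_{Q\in A\cap\widehat T}c_Q^2+\sum_{K\in A\cap T}|y|_K^2 .$$
Both $w_A$ and $\mu(A)^2$ are additive in $A$. Moreover $w_{\mathcal D}=w$ and $\mu(\mathcal D)\lesssim\|w\|_T$.

Let $\varrho^A$ be the defect of $(w_A,\phi_{A\cap\widehat T})$. By (6.4), (H1) and (3.3),
$$\varrho_K^A\preceq\omega_K(\phi_{A\cap\widehat T})+|\mathbf 1_Ay|_K .$$
So (4.2) gives
$$\varrho^A(M)\lesssim2^{-\mathsf d(A,M)/2}\mu(A)\qquad(M\subset T). \tag{6.6}$$

Insert this into Lemma 8. Splitting the first pairing at distance $r$ from $A$ gives
$$|B(w,w_A)|\lesssim\big(e(A^r)+2^{-r/2}E\big)\,\mu(A). \tag{6.7}$$
Splitting the second at distance $\mathsf d(A,A')/2$ from $A$, and using (4.1), gives
$$|B(w_{A'},w_A)|\lesssim2^{-\mathsf d(A,A')/4}\mu(A)\mu(A'). \tag{6.8}$$

**Proof of Theorem 1.** Take $A=\mathcal D$ in (6.7). Coercivity gives
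$$\mu(\mathcal D)\lesssim\|w\|_T\lesssim E. \tag{6.9}$$
Thus $\eta_T\le\eta(V)+\eta^0(w)\lesssim E$. Lemma 6(a) and (6.5) close the chain:
$$\eta_T\lesssim E\lesssim\min_{X_T}\operatorname{Err}_T\le\operatorname{Err}_T(U)\lesssim\eta_T .\qquad∎$$

**Proof of Theorem 2.** Let $r$ be a large integer. The $r$ shells $M^{(k+1)r}\setminus M^{kr}$, $1\le k\le r$, are disjoint. By (6.9), one of them, call it $A'$, has $\mu(A')\lesssim r^{-1/2}E$.

For that $k$, put $A=M^{kr}$ and $A''=\mathcal D\setminus(A\cup A')$. Then $\mathsf d(A,A'')\ge r$. By (H3) and (6.7)–(6.9),
$$\begin{aligned}\|w_A\|_T^2\lesssim B(w_A,w_A)&=B(w,w_A)-B(w_{A'},w_A)-B(w_{A''},w_A)\\&\lesssim E\,e(M^{r(r+1)})+r^{-1/2}E^2 .\end{aligned}$$

Since $U=V+w_A+w_{\mathcal D\setminus A}$, Lemma 6(b), (3.4) and (6.6) give
$$\eta(U;M)\lesssim e(M^C)+\|w_A\|_T+2^{-r/2}E .$$
Therefore
$$\eta(U;M)^2\lesssim E\,e(M^{r(r+1)})+r^{-1/2}E^2,$$
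with a constant independent of $r$. Choose $r$ large, apply Young's inequality, and use $E\simeq\eta_T$. ∎

## 7. Proof of Theorem 3 and Corollary 4

We need the closure estimate of Binev, Dahmen and DeVore (2004). Here is a version of their argument for our meshes.

**Lemma 9.** For arbitrary marked sets, $\#T_\ell-\#T_0\lesssim\sum_{k<\ell}\#M_k$.

*Proof.* Write $x_Q$ for the centre of $Q$. Every split cube $Q$ has a *cause*: a cube $Y$ marked in the same step, with $h_Y\le h_Q$ and $|x_Y-x_Q|\lesssim h_Q$. This holds because sizes double along the chain in step 3.

Let $Y_0$ be the cause of $Q$, and let $Y_{m+1}$ be the cause of the parent of $Y_m$, continuing until $Y_m\in T_0$. These cubes are distinct, since they were marked at strictly decreasing steps. They satisfy $h_{Y_{m+1}}\le2h_{Y_m}$ and $|x_{Y_{m+1}}-x_{Y_m}|\lesssim h_{Y_m}$.

Stop when the sum of their sides first reaches $h_Q$. Every cube retained has side at most $h_Q$ and lies within $Ch_Q$ of $Q$. Hence
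$$1\le\sum\big\{h_Y/h_Q:\ Y\text{ marked},\ h_Y\le h_Q,\ |x_Y-x_Q|\le Ch_Q\big\}.$$
Sum over split cubes $Q$. Each marked $Y$ contributes $\lesssim\sum_{m\ge0}2^{-m}$. ∎

Let $I(T)$ be the set of cubes of side at most $h_0$ that strictly contain an element of $T$. Then $\#I(T)=(\#T-\#T_0)/(2^d-1)$, and Lemma 7 says
$$\sum_{Q\notin I(T),\ h_Q\le h_0}e_Q^2\lesssim E(T)^2 . \tag{7.1}$$

**Linear convergence.** Apply Theorem 2 to $M_k$ with $\varepsilon=\theta/2$. The marking criterion gives
$$\eta_k^2\lesssim\sum_{Q\in T_k\cap M_k^R}e_Q^2 .$$
The sets $M_k$ are pairwise disjoint, because marked cubes are split. By (2.1), each $Q$ therefore belongs to at most $C_d^R$ of the sets $M_k^R$. For $k\ge\ell$, $T_k$ is disjoint from $I(T_\ell)$. So (7.1) and Theorem 1 give
$$t_\ell:=\sum_{k\ge\ell}\eta_k^2\le C_1\eta_\ell^2$$
with some $C_1>1$. Hence $t_{\ell+1}\le(1-C_1^{-1})t_\ell$, and
$$\eta_{\ell+k}^2\le C_1(1-C_1^{-1})^k\eta_\ell^2 .$$

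**Instance optimality.** Take $R$ from Theorem 2 with $\varepsilon=(1-\theta)/2$. Let $\lambda>0$ be small, to be fixed below. By linear convergence there is $m$ with $\eta_{k+m}\le\lambda\eta_k$ for all $k$.

Suppose a mesh $T'$ satisfies
$$E(T')\le\lambda\eta_k\qquad\text{for all }k<\ell. \tag{7.2}$$
Consider the current elements that are split both by $T'$ and by the algorithm within the next $m$ steps:
$$\mathcal R_k=T_k\cap I(T')\cap I(T_{k+m}).$$
For $k<\ell$, applying (7.1) to $T'$ and to $T_{k+m}$ gives
$$\sum_{K\in T_k\setminus\mathcal R_k}e_K^2\lesssim E(T')^2+\eta_{k+m}^2\le2\lambda^2\eta_k^2 .$$

Let $M=T_k\setminus\mathcal R_k^R$. Then $M^R\cap\mathcal R_k=\emptyset$, so Theorem 2 yields
$$\eta(U_{T_k};M)^2\le\Big(C\lambda^2+\frac{1-\theta}2\Big)\eta_k^2,$$
with $C$ independent of λ. Fix λ so that $C\lambda^2\le(1-\theta)/2$. Then $T_k\cap\mathcal R_k^R$ satisfies the marking criterion, and hence
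$$\#M_k\le C_{\min}C_d^R\,\#\mathcal R_k .$$

A cube belongs to at most $m$ of the sets $\mathcal R_k$, because membership forces it to be split within $m$ steps. All these sets lie in $I(T')$. By Lemma 9,
$$\#T_\ell-\#T_0\lesssim\sum_{k<\ell}\#\mathcal R_k\le m\,\#I(T').$$
Thus (7.2) implies $\#T_\ell-\#T_0\le C_2(\#T'-\#T_0)$.

Set $c=1/(2C_2)$ and let $T'$ be as in Theorem 3. If $T_\ell=T_0$, then $T'=T_0$ and Theorem 1 applies. Otherwise (7.2) must fail, so for some $k<\ell$,
$$\eta_\ell\lesssim\eta_k<\lambda^{-1}E(T').$$
Theorem 1 completes the proof of Theorem 3. ∎

**Other indicators.** This proof also applies to any indicators with $\tilde\eta_K\preceq\eta_K(U_T)$ and $\tilde\eta(T)\simeq\eta_T$, since they inherit Theorems 1 and 2. For $p=1$ we have $\Delta v_{K,i}=0$, so replacing $K_i$ by $K\cap\Omega_i$ gives such indicators. In particular, Theorem 3 holds for conforming $\mathbb Q_1$ elements with the textbook residual estimator, for every θ∈(0,1).

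**Proof of Corollary 4.** Constants here may depend on the data.

Suppose $\#\{Q:e_Q>t\}\lesssim t^{-\nu}$. Starting from $T_0$, repeatedly mark and refine all elements with $e_K>t$. By Lemma 9, for small $t$ this stops at a mesh $T'$ with
$$\#T'\lesssim t^{-\nu},\qquad E(T')\le t(\#T')^{1/2}\lesssim t^{s\nu}.$$
Choose $t^{-\nu}$ to be a small multiple of $\#T_\ell$ and apply Theorem 3.

Conversely, (7.1) gives
$$\#\{Q:e_Q>t\}\lesssim\#T_\ell+t^{-2}\eta_\ell^2 .$$
If some $\eta_\ell$ vanishes, this count is bounded. Otherwise $\#T_\ell\to\infty$ and $\#T_{\ell+1}\le2^d\#T_\ell$, so we can choose $\#T_\ell\simeq t^{-\nu}$. The count is then $O(t^{-\nu})$.

For the last assertion, take $P$ constant when $\operatorname{dist}(Q,\mathcal C)\le2\sqrt d\,h_Q$. Otherwise take the degree-$p$ Taylor polynomials of the $u_i$, and use $f=-a_i\Delta u_i$ and $\tau(u)=0$. This gives
$$e_Q\lesssim h_Q^\beta\big(1+\operatorname{dist}(Q,\mathcal C)/h_Q\big)^{\beta-p-d/2}.$$
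The number of cubes of side $h$ with $e_Q>t$ is therefore
$$\lesssim\min\Big\{h^{-d},\ (h^\beta/t)^{d/(p+d/2-\beta)}\Big\}.$$
The two bounds agree at $h^{p+d/2}=t$, and their minimum decreases geometrically on both sides. The sum over dyadic $h$ is $O(t^{-d/(p+d/2)})$, which is the required bound for $s=p/d$. ∎
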